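# Quadratically many positive hyperbolic orbits for nondegenerate Reeb flows in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nondegenerate Reeb flow on a closed connected three-manifold with at least three simple closed orbits has infinitely many simple positive hyperbolic orbits. No transversality of invariant manifolds and no global surface of section is assumed. This answers a question of Asaoka and Shibata. Moreover, the number of these orbits with period at most $T$ is at least $cT^2$ for all large $T$. We prove the same bound for nondegenerate area-preserving diffeomorphisms of an open disk of finite area with at least two periodic points, with no assumption at the boundary.

## 1. Introduction

Flows, forms and diffeomorphisms are $C^\infty$. A Reeb flow in dimension three, or a surface diffeomorphism preserving an area form, is *nondegenerate* if no multiplier of a periodic orbit is a root of unity. A simple periodic orbit is *positive hyperbolic* if its multipliers, taken at the minimal period, are positive real numbers different from $1$.

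We write $\pi_+(T)$ for the number of simple positive hyperbolic Reeb orbits of period at most $T$. For a map $f$, we write $\pi_+(f,n)\in\mathbb N\cup\{\infty\}$ for the number of positive hyperbolic orbits of minimal period at most $n$.

### Previous results

Colin, Dehornoy and Rechtman [CDR] proved that a nondegenerate Reeb flow on a closed connected three-manifold has two or infinitely many simple closed orbits. If there are two, both are elliptic and the manifold is a sphere or a lens space [HT]. Cristofaro-Gardiner, Hutchings and Pomerleano [CHP] asked whether a positive hyperbolic orbit exists in every other case, and proved this when $b_1>0$.

Asaoka and Shibata [AS1, Theorem 1.1] considered a nondegenerate diffeomorphism of the closed disk that preserves a finite area form on the interior. They showed that two interior periodic points force infinitely many positive hyperbolic ones, and applied this to disk-like Birkhoff sections. They asked whether every nondegenerate Reeb flow with at least three simple closed orbits has infinitely many simple positive hyperbolic orbits.

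The best results known to us are the following.

* The answer is yes if, in addition, all stable and unstable manifolds intersect transversely (Asaoka–Shibata [AS2, Theorem 1.1]).
* Without transversality, there is at least **one** simple positive hyperbolic orbit (Shibata [Sh]).
* A nondegenerate area-preserving diffeomorphism of the interior of a compact surface, with finite area and infinitely many periodic points, has infinitely many positive hyperbolic ones under a boundary hypothesis. The map must extend to a homeomorphism with finitely many boundary periodic points, all of index $0$ or $-1$ [AS2, Theorem 1.3].

None of these statements gives a growth rate. For the number of *all* periodic orbits, quadratic lower bounds are known for annulus maps [Ne, LWY], and for sphere maps and geodesic flows on $S^2$ [Al]. It is conjectured that every Reeb flow on a closed connected three-manifold has either two closed orbits or at least quadratic orbit growth; see [A+].

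### New results

**Theorem A.** *Let $\lambda$ be a nondegenerate contact form on a closed connected three-manifold $Y$, with at least three simple closed Reeb orbits. Then*
$$\liminf_{T\to\infty}\frac{\pi_+(T)}{T^2}>0 .$$

This answers the question of [AS1, AS2] in full. It also proves the quadratic growth conjecture for all nondegenerate contact forms. Neither hypothesis can be dropped, as the round sphere and the irrational ellipsoids show.

**Theorem B.** *Let $S$ be the interior of a compact connected surface, and let $d\lambda$ be an exact area form on $S$. Let $f$ be a nondegenerate diffeomorphism of $S$ such that $f^*\lambda-\lambda$ is exact. If $f$ has periodic points of arbitrarily large minimal period, then $\liminf_{n\to\infty}\pi_+(f,n)/n^2>0$.*

**Corollary C.** *Let $E\subset S^2$ be finite. Let $f$ be a nondegenerate diffeomorphism of $S^2\setminus E$ preserving an area form of finite total area. If $\#E+\#\mathrm{Per}(f)\ge3$, then $\liminf_{n\to\infty}\pi_+(f,n)/n^2>0$.*

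For $\#E=1$, this is [AS1, Theorem 1.1] with every boundary hypothesis removed and with a quadratic bound. We do not treat non-exact maps in positive genus, and we do not claim that the exponent $2$ is optimal.

### Method

We show that a nondegenerate Reeb flow has a Birkhoff section, or a cycle of saddle connections, or positive entropy (§5). Positive entropy is treated in §2, Birkhoff sections in §3, and cycles of connections in §4.

Several ideas come from earlier work. The use of the Poincaré–Birkhoff theorem on an annular cover follows Le Calvez [LC2]. The persistence of pseudo-Anosov orbits goes back to Asimov and Franks [AF]. Section 4 applies Aubry–Mather theory [Ba] to a separatrix map. Lemma 5.2 refines an area argument of Hofer, Wysocki and Zehnder [HWZ, Proposition 7.5]. The distinction between connections and crossing intersections appears in [CDR, §4].

## 2. Counting, and positive entropy

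We use the following classical fact.

**(F)** For every nonempty open interval $J\subset\mathbb R$ there is $c>0$ such that, for large $n$, $J$ contains at least $cn^2$ reduced fractions $p/q$ with $1\le q\le n$.

**Lemma 2.1.** *Let $X$ be an irreducible subshift of finite type that is not a single periodic orbit, and let $\epsilon:X\to\{\pm1\}$ be continuous. Consider the periodic orbits along which the product of $\epsilon$ over one minimal period is $+1$. For some $c>0$ and all large $n$, at least $e^{cn}$ of them have minimal period at most $n$.*

*Proof.* Recode $X$ as the edge shift of a strongly connected graph, with $\epsilon$ a function of the edge. The graph is not a cycle, so some vertex has two distinct first-return loops $a,b$.

For a prime $m$, consider the $(2^m-2)/m$ nonconstant cyclic words of length $m$ in the blocks $aa$ and $bb$. Each has sign $+1$ and length $O(m)$. Every change between $a$ and $b$ occurs at a block boundary, so the orbit determines the block decomposition. Different cyclic words therefore give different orbits. Since $m$ is prime, each word traverses its orbit exactly once. Bertrand's postulate gives the bound for all large $n$. ∎

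**Proposition 2.2.** *If the Reeb flow has positive topological entropy, then $\pi_+(T)\ge e^{cT}$ for some $c>0$ and all large $T$.*

*Proof.* We use Katok's theorem [Ka] in its version for nonsingular three-dimensional flows [LY, LS]. It gives a hyperbolic set on which the flow is a suspension of an irreducible subshift of finite type with positive entropy. The base is totally disconnected, so the unstable line bundle over it can be oriented. Let $\epsilon$ record whether the return map preserves this orientation. The roof function is bounded, so Lemma 2.1 gives the result. ∎

## 3. Surface maps

A nondegenerate area-preserving fixed point with derivative $A$ has index $\operatorname{sign}(2-\operatorname{tr}A)$. Thus the index is $-1$ exactly when the eigenvalues of $A$ are positive and real. For Nielsen–Thurston theory we refer to [FM, FLP]. Ends of surfaces are regarded as punctures.

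### 3.1. Setup for Theorem B

We first remove finitely many periodic orbits so that the mapping class of $f$ has infinite order.

Choose a finite invariant set $Q$ with $\chi(S\setminus Q)<0$. Suppose the class of $f$ on $S\setminus Q$ has finite order $k$. Choose an orbit $O\not\subset Q$ of minimal period greater than $k$. If the class on $S\setminus(Q\cup O)$ had finite order, Nielsen's realization theorem would give a finite order representative $\varphi$. After filling in $O$, the map $\varphi^k$ has finite order and is isotopic to the identity on $S\setminus Q$. Since $\chi(S\setminus Q)<0$, it is the identity. This is impossible, because $\varphi$ acts on $O$ as $f$ does.

So we may assume that $\chi(S)<0$ and that the class of $f$ has infinite order. By the Nielsen–Thurston classification, either a power of this class is a nontrivial multitwist, or the class has a pseudo-Anosov piece.

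Give $S$ a complete hyperbolic metric of finite area, with universal cover $D$ and deck group $\Gamma$. Let $\mathcal G$ be the group of all lifts of all powers of $f$. A lift of $f^n$ has *degree* $n$. Lifts of homeomorphisms extend to homeomorphisms of the closed disk $\overline D$, and their boundary values do not change under isotopy [CC].

Since $\Gamma$ acts freely, the degree is injective on the stabilizer in $\mathcal G$ of a point $z\in D$. If $z$ lies over a point of minimal period $m$, this stabilizer is therefore generated by an element of degree $m$. This gives the following criterion.

**(∗)** *Suppose $g\in\mathcal G$ has degree $n>0$, is not a proper power, and has a fixed point of index $-1$. Then that point projects to a positive hyperbolic orbit of minimal period $n$. Non-conjugate elements with these properties give different orbits.*

### 3.2. The multitwist case

Suppose $f^k$ is isotopic to a product of nonzero powers of Dehn twists about disjoint, essential, non-peripheral, pairwise non-isotopic curves. Choose a lift of one of these curves. Let $\xi_\pm$ be its endpoints, and let $\gamma$ generate its stabilizer in $\Gamma$.

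Let $\mathcal A\subset\mathcal G$ be the subgroup fixing both $\xi_+$ and $\xi_-$. Its elements commute with $\gamma$. It contains elements of degree $k$, and $\mathcal A\cap\Gamma=\langle\gamma\rangle$. Hence $\mathcal A\cong\mathbb Z^2$, with a basis $\gamma,H$ where $H$ has degree $d>0$.

The quotient of the strip $\overline D\setminus\{\xi_\pm\}$ by $\gamma$ is a closed annulus. Translation numbers on the two boundary lines of the strip give homomorphisms $\rho_0,\rho_1:\mathcal A\to\mathbb R$ with $\rho_i(\gamma)=1$.

We claim that $\rho_0(H)\ne\rho_1(H)$. Two components of the complement of the lifted twisting annuli are adjacent to our curve. The multitwist has lifts $F_0$ and $F_1$ equal to the identity on these respective components, and $F_1=F_0\gamma^m$ with $m\neq0$. Each component covers a surface of negative Euler characteristic, so $F_i$ fixes a point of the $i$-th boundary line. For the corresponding lifts of $f^k$ we get $\rho_0(F_0)=0$ and $\rho_1(F_0)=-m$. Thus $\rho_0\neq\rho_1$, which proves the claim.

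For each reduced fraction $p/q$ strictly between $\rho_0(H)$ and $\rho_1(H)$, put
$$g=g_{p/q}=H^q\gamma^{-p}.$$
This map moves the two boundary lines in opposite directions.

We use the Poincaré–Birkhoff theorem in Kerékjártó's form [Gu]: such a lift has a fixed point unless some essential simple loop of the annulus is disjoint from its image. Such a loop could be taken smooth and interior. By exactness, the lift of $\lambda$ has the same integral over the loop and over its image. The two loops would then bound an annulus of zero area, which is impossible. So $g$ has a fixed point.

Identify the strip with $\mathbb R\times[0,1]$ so that $\gamma$ is the unit translation. The vector field $g(z)-z$ descends to the annulus. It is nonzero and horizontal on the boundary, so the indices of its zeros sum to $0$. By nondegeneracy there are finitely many zeros, each of index $\pm1$. Hence $g$ has a fixed point of index $-1$.

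It remains to check the algebraic conditions in (∗). The fixed set of $g_{p/q}$ on $\partial D$ is exactly $\{\xi_\pm\}$. So any root of $g_{p/q}$, and any element conjugating it to some $g_{p'/q'}$, lies in the stabilizer $\mathcal A'$ of this pair.

All elements of $\mathcal A'\setminus\mathcal A$, if there are any, act on $\mathcal A$ by the same automorphism $\iota$, and $\iota(\gamma)=\gamma^{-1}$. Distinct $g_{p/q}$ are linearly independent in $\mathcal A$, so $\iota$ fixes at most one of them. Discard that one. The others have no root in $\mathcal A'\setminus\mathcal A$ and are primitive in $\mathcal A$, so they are not proper powers. Each conjugacy class contains at most two of them.

Since $g_{p/q}$ has degree $dq$, (∗) and (F) give the quadratic bound.

### 3.3. The pseudo-Anosov case

Choose $\varphi$ isotopic to $f$ with an open piece $S_0$ of minimal period $d$, such that $\varphi^d|_{S_0}$ is conjugate to a pseudo-Anosov map $\psi$ of a punctured surface. Let $\Lambda>1$ be its dilatation. The isotopy gives an isomorphism $g\mapsto g_\varphi$ from $\mathcal G$ to the group of lifts of powers of $\varphi$.

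Take a Markov partition for $\psi$, with a flat chart on each rectangle. Each branch of $\psi$ has derivative $\pm\operatorname{diag}(\Lambda,\Lambda^{-1})$. The coding is irreducible and finite-to-one, and it is one-to-one over all but finitely many periodic orbits. By Lemma 2.1, $\psi$ has exponentially many nonsingular periodic orbits with positive multipliers.

Let $x$ lie on one of them, with minimal $\psi$-period $n$. Choose $g$ of degree $dn$ such that $g_\varphi$ fixes a lift $\tilde x$ of $x$.

*Claim: $\tilde x$ is the only fixed point of $g_\varphi$ in $D$, and $g$ fixes no parabolic point of $\Gamma$.*

Let $\tilde S_0$ be the component of the preimage of $S_0$ containing $\tilde x$. Its completion in the singular flat metric is a CAT(0) space, with one added point for each boundary line and each cusp of $\tilde S_0$. The map $g_\varphi$ acts affinely on this space and sends geodesics to geodesics. It multiplies their horizontal and vertical variations by $\Lambda^{n}$ and $\Lambda^{-n}$. The geodesic between two fixed points would be invariant, so both of its variations would vanish. Hence $\tilde x$ is the only fixed point in the completion.

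In particular, $g_\varphi$ preserves no boundary line and no cusp of $\tilde S_0$. Every point of $D\setminus\tilde S_0$, and every parabolic point that is not a cusp of $\tilde S_0$, lies on or behind a unique boundary line. The claim follows.

A root of $g_\varphi$ commutes with it and so fixes $\tilde x$. As $x$ has minimal $\varphi$-period $dn$, the element $g$ is not a proper power. The claim also shows that different orbits give non-conjugate elements $g$.

Let $f_t$ be the isotopy from $\varphi$ to $f$, and let $g_t$ be the corresponding lift of $f_t^{dn}$. The set
$$Z=\{(t,y): y\text{ is the projection of a fixed point of }g_t\}$$
is open and closed in $\{(t,y):f_t^{dn}(y)=y\}$.

The set $Z$ is also compact. Indeed, the isotopy extends continuously over the punctures. So a fixed point of $g_t$ sufficiently deep in a horoball, uniformly in $t$, would force $g_t$ to fix the parabolic point of that horoball. The claim excludes this.

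By homotopy invariance, the total fixed point index of the slice $Z_t$ is independent of $t$. For $\varphi$ the slice is $\{x\}$, which has index $-1$. Thus $g$ has a fixed point of index $-1$. By (∗), $\pi_+(f,n)$ grows at least exponentially. This completes the proof of Theorem B. ∎

### 3.4. Proof of Corollary C

After removing a periodic orbit if necessary, we may assume $E\neq\emptyset$. The map extends to an orientation-preserving homeomorphism of $S^2$ that preserves a finite non-atomic measure of full support. It has at least three periodic points, and by nondegeneracy it does not have finite order. Le Calvez proved that such a homeomorphism has periodic points of arbitrarily large minimal period ([LC1]; see also [LC2]).

Let $\lambda$ be a primitive of the area form. For $e\in E$, the integrals of $\lambda$ over positively oriented simple loops shrinking to $e$ have a limit, by Stokes' theorem and finiteness of the area. Adding a closed form changes these limits by arbitrary numbers of sum zero, so we may make them all equal. Then $f^*\lambda$ has the same limits as $\lambda$. The closed form $f^*\lambda-\lambda$ therefore has zero period around each puncture, and is exact. Theorem B applies. ∎

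## 4. Cycles of saddle connections

Let $\phi^t$ be the Reeb flow of a nondegenerate contact form $\lambda$. The *action* of an oriented curve is the integral of $\lambda$ over it. A *holonomy* is a map $F(z)=\phi^{t(z)}(z)$ between transversals, with $t$ smooth. It satisfies
$$F^*\lambda=\lambda+dt. \tag{1}$$
So holonomies preserve area and the actions of loops.

### 4.1. The local model

We use the Birkhoff normal form together with the symplectic Sternberg theorem [BLW]. In suitable smooth area-preserving coordinates, the return map of a hyperbolic closed orbit is
$$(x,y)\mapsto\pm\big(xe^{-u(xy)},\,ye^{u(xy)}\big),\qquad u(0)>0 .$$
Up to a smooth time change, the flow near the orbit is therefore generated by
$$\partial_s-u(xy)\,x\,\partial_x+u(xy)\,y\,\partial_y,\qquad (s+1,x,y)\sim(s,\pm x,\pm y).$$
Here $d\lambda=dx\wedge dy+ds\wedge dI$, where $I=\int_0^{xy}u$. Put $\kappa=1$ for the sign $+$ and $\kappa=2$ for the sign $-$.

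Take a small *box* $\{|x|,|y|\le\delta\}$. The components of its face $\{|x|=\delta\}$ are the *entrance annuli*, and those of $\{|y|=\delta\}$ are the *exit annuli*. On each annulus use the coordinates
$$\theta=s/\kappa\in\mathbb R/\mathbb Z,\qquad v=\kappa I,$$
so that $d\lambda=\pm d\theta\wedge dv$.

The *core* $\{v=0\}$ meets each orbit of one stable or unstable branch exactly once. By Stokes' theorem on that branch, the core, oriented by $\theta$, has positive action. The halves $\{v>0\}$ and $\{v<0\}$ are the *sides* of the core. On each side we use the coordinates $(\theta,r)$, where $r=|v|$.

Crossing the box takes $s$-time $\log(\delta^2/|xy|)/u(xy)$. It sends each entrance side to an exit side by a map
$$L(\theta,r)=(\theta+w(r),r).$$
As $r\to0$,
$$w(r)=\nu\log(1/r)+O(1),\qquad w'(r)\to-\infty, \tag{2}$$
for a constant $\nu>0$. The Reeb time of the passage is $O(\log(1/r))$.

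Now fix finitely many hyperbolic orbits with disjoint boxes. An exit core is a *connection* if a holonomy $\Phi$ with positive flight time maps it onto an entrance core. Otherwise it is *free*.

The map $\Phi$ is defined near the core and sends sides to sides. By (1) it preserves the orientations of the cores. In the coordinates $(\theta,r)$, it is therefore smooth up to $r=0$ and preserves $d\theta\wedge dr$.

If an entrance side leads through its box to a connection, $\Phi\circ L$ sends it to an entrance side, which we call its *successor*. A *cycle of connections* is a cyclic sequence of distinct entrance sides $\sigma_0,\dots,\sigma_{\ell-1}$, each followed by its successor.

### 4.2. Orbits near a cycle

**Proposition 4.1.** *If there is a cycle of connections, then $\liminf_{T\to\infty}\pi_+(T)/T^2>0$.*

*Proof.* Let $G_i=\Phi_i\circ L_i:(\theta,r)\mapsto(\theta',r')$ be the map from $\sigma_i$ to $\sigma_{i+1}$. It is defined for small $r>0$, and we lift it to $\theta\in\mathbb R$. The index $i$ is extended $\ell$-periodically. By (2), uniformly in $\theta$ as $r\to0$,
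$$\theta'-\theta=\nu_i\log(1/r)+O(1),\qquad C^{-1}r\le r'\le Cr,\qquad \partial\theta'/\partial r\to-\infty. \tag{3}$$

Choose $r_*>0$ so small that a trajectory defining $G_i$ and starting with $r<r_*$ meets no entrance collar $\{|v|<r_*\}$ between its endpoints. This is possible for two reasons. The passage through the box meets no further entrance annulus. The rest of the trajectory has bounded duration and is close to a segment of the connection, which meets the entrance cores only at its final point.

**Step 1: generating functions.** By (3), there is $M\ge1$ such that $r$ and $r'$ are smooth functions $r_i(\theta,\theta')$ and $r_i'(\theta,\theta')$ on $\{\theta'-\theta\ge M-1\}$. They are invariant under $(\theta,\theta')\mapsto(\theta+1,\theta'+1)$ and decay exponentially in $\theta'-\theta$. Area preservation gives
$$m_i:=-\partial_2r_i=\partial_1r_i'>0 .$$
Hence
$$r_i(\theta,\theta')=\int_{\theta'}^\infty m_i(\theta,b)\,db,\qquad r_i'(\theta,\theta')=\int_{-\infty}^\theta m_i(a,\theta')\,da. \tag{4}$$

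Extend $m_i$ from $\{\theta'-\theta\ge M\}$ to a positive smooth function on $\mathbb R^2$ with the same invariance, equal to $1$ where $\theta'-\theta\le M-1$. Extend $r_i$ and $r_i'$ by (4), and set
$$h_i(\theta,\theta')=\iint_{a<\theta,\ b>\theta'}m_i(a,b)\,da\,db .$$
This integral converges by the exponential decay. We have
$$\partial_1h_i=r_i,\qquad \partial_2h_i=-r_i',\qquad \partial_1\partial_2h_i=-m_i<0.$$
Also $h_i>0$, and $h_i\to\infty$ uniformly as $\theta'-\theta\to-\infty$. Since $r_i$ is positive, periodic and decreasing in $\theta'$, we have, uniformly,
$$r_i\to0\iff\theta'-\theta\to+\infty,\qquad\text{and in that case } r_i'\to0. \tag{5}$$

**Step 2: minimizers are Reeb orbits.** Let $p/q$ be reduced, with $q\geq 1$. On real sequences with $\theta_{i+\ell q}=\theta_i+p$, consider
$$W=\sum_{i=0}^{\ell q-1}h_i(\theta_i,\theta_{i+1}).$$
Its sublevel sets are compact modulo integer translation, so it has a minimizer. Critical points satisfy
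$$r_{i-1}'(\theta_{i-1},\theta_i)=r_i(\theta_i,\theta_{i+1}). \tag{6}$$

We recall Aubry's argument that minimizers are totally ordered. Since $\partial_1\partial_2h_i<0$,
$$W(\min(\theta,\tilde\theta))+W(\max(\theta,\tilde\theta))\le W(\theta)+W(\tilde\theta).$$
So the termwise minimum of two minimizers is a minimizer. By (6) and strict monotonicity, two ordered critical sequences that agree at one index agree at both neighbouring indices, hence everywhere. Comparing $\theta$ with $\min(\theta,\tilde\theta)$ shows that $\theta$ and $\tilde\theta$ are ordered.

Apply this to $\tilde\theta_i=\theta_{i+\ell}-k$, where $k$ is the largest integer less than $p/q$. The mean of $\theta_{i+\ell}-\theta_i$ is $p/q$, so
$$\theta_{i+\ell}-\theta_i\ge k\ge p/q-1\quad\text{for all } i .$$
Among any $\ell$ consecutive increments $\theta_{i+1}-\theta_i$, one is therefore at least $(p/q-1)/\ell$. By (5) and (6), if one increment tends to infinity, so does the next. Applying this at most $\ell-1$ times shows that the smallest increment tends to infinity as $p/q\to\infty$, uniformly in $q$.

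Fix $A$ such that, for $p/q>A$, all increments are at least $M$ and all $r_i(\theta_i,\theta_{i+1})$ are less than $r_*$. The points $(\theta_i,r_i(\theta_i,\theta_{i+1}))$ then form an orbit of the original maps $G_i$. They define a closed Reeb trajectory.

Since $\gcd(p,q)=1$, its initial point has minimal period $q$ under $G=G_{\ell-1}\circ\dots\circ G_0$. By the choice of $r_*$, the trajectory is simple, and it determines $p/q$. By (3), its Reeb period is at most a constant times the sum of the increments, which is $p$.

**Step 3: the orbit is positive hyperbolic.** This is the observation of MacKay and Meiss [MM]. The eigenvalue equation for the Hessian of $W$ at the minimizer has the form
$$-m_{i-1}\zeta_{i-1}+b_i\zeta_i-m_i\zeta_{i+1}=\mu\zeta_i .$$
The monodromy of this recurrence over $\ell q$ steps has determinant $1$. Its trace $\Delta(\mu)$ is a polynomial with leading term $(-\mu)^{\ell q}/\prod m_i$, so $\Delta(\mu)\to+\infty$ as $\mu\to-\infty$.

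If $\Delta(0)<2$, then $\Delta(\mu)=2$ for some $\mu<0$. The recurrence then has a nonzero $\ell q$-periodic solution, so the Hessian has a negative eigenvalue. This is impossible at a minimum.

For $\mu=0$ the recurrence is the linearization of (6). Hence $\operatorname{tr}DG^q=\Delta(0)\ge2$, and nondegeneracy makes the inequality strict.

Finally, apply (F) to the interval $(A,A+1)$. ∎

## 5. Broken books

A *Birkhoff section* is a compact immersed surface whose boundary covers closed orbits, whose interior is embedded and transverse to the flow, and which meets every orbit segment of some fixed length.

We use the broken book theorem [CDR, Theorem 1.1 and §2.4]; see also the summary in [CM, §2.2]. It gives two possibilities for a nondegenerate Reeb flow.

If the broken binding is empty, the flow has a Birkhoff section, namely a page of a rational open book.

Otherwise there are a finite union $K$ of closed orbits, a nonempty union $K_b\subset K$ of hyperbolic orbits, and a surface $S$ with the following properties.

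* **(B1)** $S$ is the interior of a compact, possibly disconnected, immersed surface with boundary in $K$. It is properly embedded in $Y\setminus K$ and transverse to the flow.
* **(B2)** Every orbit in $Y\setminus K$ meets $S$. A forward or backward half-orbit in $Y\setminus K$ that misses $S$ converges to an orbit of $K_b$.
* **(B3)** Sufficiently small local stable and unstable manifolds of $K_b$ are disjoint from $S$.

Here $S$ is the union of the interiors of the rigid pages. Property (B3) holds because the local invariant manifolds lie in the hyperbolic sectors of the broken book, whereas the rigid pages approach $K_b$ in the radial sectors. By (B1), $d\lambda$ is an area form of finite total area on $S$, and $S$ has no closed component.

Throughout this section we assume the second possibility.

Choose small boxes around the orbits of $K_b$, as in §4.1. Flow each exit core forward until it first meets $S$, and each entrance core backward until it first meets $S$. The hitting times are finite by (B2) and (B3), and smooth by (B1). We obtain finite unions $C^u$ and $C^s$ of circles in $S$. The circles within each union are disjoint, but $C^u$ may meet $C^s$. We transport the coordinates $(\theta,v)$, the sides, and the terms *free* and *connection* to these circles and their collars.

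By (B2), the first return map is a diffeomorphism
$$P:S\setminus C^s\to S\setminus C^u .$$
Let $D_k$ be the domain of $P^k$, and let $\tau_k$ be its flight time. The sets $D_k$ are open, with $D_0=S$ and $D_{k+1}=D_k\setminus P^{-k}(C^s)$. Moreover,
$$\tau_k(x)\to\infty\quad\text{as } x\in D_k \text{ tends to a point of } S\setminus D_k. \tag{7}$$
Indeed, if the times stayed bounded along a sequence, properness and transversality would give $k$ returns for the limit point.

### 5.1. Free circles

**Lemma 5.1.** *A free circle $c\subset C^u$ meets $D_k$ for every $k$.*

*Proof.* Otherwise take the largest $k$ with $c\cap D_k\ne\emptyset$. Then $P^k(c\cap D_k)\subset C^s$. If $c\subset D_k$, then $P^k(c)$ is a component of $C^s$, so $c$ is a connection.

Hence $c\cap D_k$ has a component $J$ that is an open arc with endpoints outside $D_k$. For a subarc $[x,y]\subset J$, (1) gives
$$\tau_k(y)-\tau_k(x)=\int_{P^k[x,y]}\lambda-\int_{[x,y]}\lambda .$$
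Both integrals are over embedded subarcs of fixed circles, so they are uniformly bounded. Thus $\tau_k$ is bounded on $J$, contradicting (7). ∎

The next lemma replaces transversality of the invariant manifolds.

**Lemma 5.2.** *Let $c\subset C^u$ be free. After translating $\theta$, there are $N\ge1$ and $\eta\in(0,\frac12)$ with the following property. For all small $\varepsilon>0$, the rectangle*
$$R=\{\eta\le\theta\le1-\eta,\ |v|\le\varepsilon\}$$
*in the collar of $c$ has its left edge in $D_N$, and no path in $R\cap D_N$ joins its left edge to its right edge.*

*Proof.* Let $a>0$ be the action of $c$. Choose $N$ so that any $N+1$ disjoint oriented simple loops in $S$, each of action at least $a/2$, include two whose difference is the oriented boundary of an annulus.

Such an $N$ exists. Disjoint noncontractible loops lie in a bounded number of oriented isotopy classes, and two in the same class bound such an annulus. A contractible loop of action at least $a/2$ positively bounds a disk of area at least $a/2$. Since $S$ has finite area, among sufficiently many such disks two are nested.

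By Lemma 5.1, after translating $\theta$ there is a rectangle
$$U=\{|\theta|\le\eta,\ |v|\le b\}\subset D_N.$$
Write $V_e=\{|v|<e\}$ for the collar of $c$ of area $2e$. Fix $e<b$ with
$$2e<a/2,\qquad 4e<2\eta(b-e).$$
An essential simple loop in $V_e$, oriented like $c$, has action within $2e$ of $a$.

*Claim: for some $e'\le e$, the set $V_{e'}\cap D_N$ contains no smooth simple loop that is essential in $V_{e'}$.*

Suppose otherwise. We choose such loops $c_N,c_{N-1},\dots,c_0$ in $V_e\cap D_N$, in this order, all oriented like $c$. When $c_j$ is to be chosen, the compact sets $P^{l-j}(c_l\cup U)$ with $l>j$ are already fixed. They miss $c$, because the image of $P$ misses $C^u$. Choose $c_j$ so close to $c$ that it misses all of them.

Put $\beta_j=P^j(c_j)$. By injectivity of $P^j$,
$$\beta_j\cap P^l(c_l\cup U)=\emptyset\qquad(j<l). \tag{8}$$
So the loops $\beta_j$ are disjoint. By (1), their actions are within $2e$ of $a$. Two of them, $\beta_j$ and $\beta_l$ with $j<l$, therefore bound an annulus $B$ of area at most $4e$.

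Let $U^\pm=U\cap\{\pm v\ge e\}$. The connected sets $P^l(U^\pm)$ miss $\beta_l$, and by (8) they miss $\beta_j$. A generic vertical segment in $U$ from $U^-$ to $U^+$ crosses $c_l$ an odd number of times. Its image under $P^l$ misses $\beta_j$, so it crosses $\partial B$ an odd number of times.

One of the sets $P^l(U^\pm)$ therefore lies in $B$. But this set has area $2\eta(b-e)>4e$. This contradiction proves the claim.

Now let $\varepsilon<e'$. The left and right edges of $R$ lie in $U\subset D_N$. A path joining them in $R\cap D_N$ could be closed up through $U$ to a loop in $V_{e'}\cap D_N$ of degree one. The first homology of an open planar surface is generated by smooth simple loops. So one of these would be essential in $V_{e'}$, contrary to the claim. ∎

### 5.2. Entropy

**Proposition 5.3.** *If the orbits of $K_b$ have no cycle of connections, then the flow has positive topological entropy.*

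*Proof.* Starting from any entrance side and taking successors, we reach a side that leads to a free exit core. In particular, free circles exist.

For each side $\sigma$ of a circle of $C^s$, following the flow in this way gives a holonomy $F_\sigma$ with positive flight time. It is defined for small $r>0$ and takes values in the collar of a free circle of $C^u$. After choosing a lift,
$$\Theta_\sigma=\theta\circ F_\sigma-\theta$$
is a continuous real-valued function. By (2), uniformly as $r\to0$,
$$v\circ F_\sigma\to0,\qquad \Theta_\sigma\to+\infty. \tag{9}$$

Let $a_0>0$ be the least action of a core. For each free circle $c$, fix $N_c$ and a rectangle $R_c$ of half-height $\varepsilon_c$ as in Lemma 5.2. Take $R_c$ so thin that it lies in an open disk $O_c\subset S$ of area less than $a_0/2$. A *crossing arc* is a smooth arc in some $R_c$ running from its left edge to its right edge.

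Let $A(e)$ be the union of the open collars $\{|v|<e\}$ of the circles of $C^s$, and let $\overline A(e)$ be its closure. Choose $\delta_0>0$ so small that:

1. the collars forming $A(2\delta_0)$ are disjoint, and every essential simple loop in one of them has action of absolute value greater than $a_0/2$;
2. each $F_\sigma$ is defined for $0<r\le\delta_0$ and maps this set into the collar $\{|v|\le\varepsilon_{c}\}$ of a free circle $c$;
3. for each free $c$ and $0\le k<N_c$, the image under $P^k$ of the left edge of $R_c$ misses $\overline A(\delta_0)$.

The third condition can be met because these images are compact and miss $C^s$.

**Step 1: doubling.** We show that there is $t_0>0$ with the following property.

*Every crossing arc has two disjoint subarcs that are mapped to crossing arcs by holonomies with flight times in $[0,t_0]$.*

There are finitely many free circles, so it suffices to treat one of them, $c$. Write $N=N_c$. We construct numbers $e_k\in(0,\delta_0)$ and compact sets $E_k\subset D_k$ by
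$$E_0=R_c,\qquad E_{k+1}=E_k\setminus P^{-k}(A(e_k))\qquad(0\le k<N).$$

Suppose $E_k$ is defined, and consider the open set
$$\Omega_k=O_c\cap P^{-k}(A(2\delta_0))\subset D_k .$$
A simple loop in $\Omega_k$ bounds a disk in $O_c$, so its action has absolute value less than $a_0/2$. By (1) and condition 1, its image under $P^k$ is inessential in its collar. Simple loops generate $H_1(\Omega_k)$. Hence $\theta\circ P^k$ has a continuous real-valued lift on $\Omega_k$.

Let $B_k$ bound the oscillation of this lift on the compact set $E_k\cap P^{-k}(\overline A(\delta_0))$. Using (9), choose $e_k$ so small that, for every side $\sigma$,
$$\min_{r=e_k}\Theta_\sigma-\max_{r=\delta_0}\Theta_\sigma\ge B_k+3. \tag{10}$$
This completes the construction. By condition 3, $E_N$ contains the left edge of $R_c$.

Let $\alpha:[0,1]\to R_c$ be a crossing arc. It starts in $E_N$. By Lemma 5.2, it does not stay in $E_N\subset D_N$. Let $s_1<1$ be maximal with $\alpha([0,s_1])\subset E_N$.

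For some $k<N$ we have $P^k\alpha(s_1)\in\partial A(e_k)$, since otherwise $\alpha(s_1)$ would be interior to $E_N$ relative to $R_c$. Also $P^k\alpha(0)\notin\overline A(\delta_0)$. So there is $s_0<s_1$ such that $P^k\alpha|_{[s_0,s_1]}$ lies in a single side $\sigma$, stays in $\{e_k\le r\le\delta_0\}$, and runs from $r=\delta_0$ to $r=e_k$.

The lifted $\theta$-coordinate of this arc changes by at most $B_k$. By (10), that of $F_\sigma P^k\alpha|_{[s_0,s_1]}$ increases by at least $3$. By condition 2, the latter arc lies in the collar $\{|v|\le\varepsilon_{c'}\}$ of a free circle $c'$. It therefore contains two disjoint arcs crossing $R_{c'}$.

The flight time of $P^k$ is bounded on $E_N$, and that of $F_\sigma$ is bounded on $\{e_k\le r\le\delta_0\}$. These bounds do not depend on $\alpha$. This proves Step 1.

**Step 2: length growth.** Fix a crossing arc $\alpha$ and a Riemannian metric on $Y$. Iterating Step 1 gives $2^n$ disjoint intervals $J\subset[0,1]$ and smooth functions $t_J:J\to[0,nt_0]$ such that each $s\mapsto\phi^{t_J(s)}\alpha(s)$ is a crossing arc.

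Crossing arcs have length bounded below, and they lie in finitely many compact transversals. So the map $(s,t)\mapsto\phi^t\alpha(s)$ has area, counted with multiplicity, at least a fixed $c_0>0$ on each of the disjoint regions
$$\{s\in J,\ t_J(s)\le t\le t_J(s)+1\}.$$
If $C_0$ bounds the speed of the flow, it follows that
$$c_0\,2^n\le C_0\int_0^{nt_0+1}\operatorname{length}(\phi^t\circ\alpha)\,dt .$$
Lengths at times differing by at most $1$ are comparable. Hence, along integers $m$,
$$\limsup_{m\to\infty}\frac1m\log\operatorname{length}(\phi^m\circ\alpha)\ge\frac{\log2}{t_0}>0 .$$
By Yomdin's theorem [Yo], the topological entropy of a $C^\infty$ map of a closed manifold is at least the exponential growth rate of the length of any smooth compact arc. Thus $h_{\rm top}(\phi^1)>0$. ∎

## 6. Proof of Theorem A

Apply the broken book theorem.

Suppose first that the broken binding $K_b$ is nonempty. If its orbits have a cycle of connections, Proposition 4.1 gives the conclusion. If they do not, Propositions 5.3 and 2.2 give it.

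Suppose now that the broken binding is empty. Then there is a Birkhoff section, and the return map of its interior is a diffeomorphism with bounded return time.

Since there are at least three simple closed orbits, there are infinitely many [CDR, Theorem 1.2]. By nondegeneracy and compactness, only finitely many have period below any given bound. So the return map has periodic points of arbitrarily large minimal period. The same holds for the first return map $f$ of some connected component of the interior.

The map $f$ is nondegenerate, and $f^*\lambda-\lambda$ is exact by (1). Let $C$ bound its return time. Distinct positive hyperbolic orbits of $f$ of minimal period at most $n$ give distinct simple positive hyperbolic Reeb orbits of period at most $Cn$. Hence
$$\pi_+(T)\ge\pi_+(f,\lfloor T/C\rfloor),$$
and Theorem B completes the proof. ∎
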